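# Futorny's conjecture on dense weight modules over affine Lie algebras and superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Futorny conjectured in 1997 that a simple weight module over an affine Kac–Moody algebra, with arbitrary weight multiplicities, is either dense or parabolically induced. We prove this for all affine types, twisted and untwisted, at every level, and extend it to affine Lie superalgebras. For affine Lie algebras we also determine all simple weight modules of nonzero level that have a nonzero finite-dimensional weight space, and we show that all weight spaces of a simple dense module have the same dimension.

## 1. Introduction

Let $\mathfrak g=\mathfrak h\oplus\bigoplus_{\alpha\in\Delta}\mathfrak g_\alpha$ be a complex affine Kac–Moody algebra or superalgebra. Let $Q$ be its root lattice, $\delta$ its indivisible imaginary root and $c$ its canonical central element. A *weight module* is a module $V=\bigoplus_{\nu\in\mathfrak h^*}V^\nu$. **The weight spaces may be infinite-dimensional.** If $V$ is simple, its support $\{\nu:V^\nu\ne0\}$ lies in one coset of $Q$, and $V$ is *dense* if the support is the whole coset. The scalar by which $c$ acts is the *level*.

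Homomorphisms $\varphi_1,\dots,\varphi_k:Q\to\mathbb R$ define a *parabolic subset*
$$P=\{\alpha\in\Delta:(\varphi_1(\alpha),\dots,\varphi_k(\alpha))\ge0\text{ lexicographically}\}.$$
For affine Lie algebras these are exactly the additively closed subsets with $P\cup-P=\Delta$ [DFG]. For superalgebras we take the displayed formula as the definition. Put
$$\mathfrak l_P=\mathfrak h\oplus\bigoplus_{\alpha\in P\cap-P}\mathfrak g_\alpha,\qquad \mathfrak n_P=\bigoplus_{\alpha\in P\setminus-P}\mathfrak g_\alpha .$$

We use the following standard consequences of the PBW theorem.

- For a simple weight $\mathfrak l_P$-module $N$ with $\mathfrak n_P$ acting by zero, the induced $\mathfrak g$-module has a unique simple quotient $L_P(N)$.
- If $\lambda$ is a weight of $N$, then $L_P(N)^\lambda=N^\lambda$, and $L_P(N)^{\lambda+\alpha}=0$ for $\alpha\in P\setminus-P$.
- If $\mathfrak n_P$ kills a nonzero weight vector $v$ of a simple weight module $V$, then $N=U(\mathfrak l_P)v$ is simple and $V\cong L_P(N)$.

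A simple weight module is *parabolically induced* if it is isomorphic to some $L_P(N)$ with $P\neq\Delta$. Otherwise it is *cuspidal*.

**Conjecture** (Futorny [F2, Conjecture 8.1]; see also [EF, Conjectures 1 and 3], [B2], [FK]). *A simple weight module over an affine Lie algebra is cuspidal if and only if it is dense.*

### Previous results

The analogue for finite-dimensional reductive Lie algebras is due to Fernando [Fe] for finite multiplicities and to Dimitrov, Mathieu and Penkov [DMP] in general. To my knowledge, the following affine cases were known.

- With arbitrary multiplicities: $A_1^{(1)}$ by Futorny [F1], $A_2^{(2)}$ by Bunke [B1], and $A_2^{(1)},A_3^{(1)},A_4^{(1)}$ in Bunke's preprint [B2].
- With all multiplicities finite: nonzero level by Futorny and Tsylke [FT], and arbitrary level by Dimitrov and Grantcharov [DG].

The parabolic induction theorems for affine superalgebras, such as those of Eswara Rao and Futorny [EF] and Yousofzadeh [Y1], also assume finite multiplicities. Non-dense simple modules with one finite-dimensional weight space were classified for $A_1^{(1)}$ in [F1].

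### New results

For a homomorphism $\varphi:Q\to\mathbb Z$, write $\mathfrak g=\mathfrak g^-_\varphi\oplus\mathfrak g^0_\varphi\oplus\mathfrak g^+_\varphi$ according to the sign of $\varphi$. A *primitive vector* is a nonzero weight vector killed by $\mathfrak g^+_\varphi$ for some $\varphi\ne0$.

**Theorem 1.** *Let $\mathfrak g$ be any affine Lie algebra or affine Lie superalgebra, and let $V$ be a simple weight module. The following are equivalent:*

1. *$V$ is not dense;*
2. *$V$ has a primitive vector;*
3. *$V$ is parabolically induced.*

*In particular, Futorny's conjecture holds.*

Thus a single missing weight forces the whole support into a half-space.

**Theorem 2.** *Every simple weight module over an affine Lie algebra is isomorphic to some $L_P(N)$, possibly with $P=\Delta$, such that the support of $N$ is stable under translation by every real root of $\mathfrak l_P$.*

Such an $N$ is dense whenever $\mathfrak l_P$ is finite-dimensional, and whenever $\mathfrak g$ is untwisted and $\mathfrak l_P$ has a real root.

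**Theorem 3.** *Let $V$ be a simple weight module over an affine Lie algebra. Then $V$ has a nonzero finite-dimensional weight space if and only if $V\cong L_P(N)$, where all nonzero weight spaces of $N$ have the same finite dimension and all nonzero real root vectors of $\mathfrak l_P$ act bijectively on $N$. If the level is nonzero, $\mathfrak l_P$ can be chosen finite-dimensional.*

For finite-dimensional $\mathfrak l_P$, these modules $N$ were classified by Mathieu [M]. So at nonzero level Theorem 3 gives a complete list. At level zero it is a reduction to modules with bounded multiplicities.

**Corollary 4.** *All weight spaces of a simple dense module over an affine Lie algebra have the same dimension. At nonzero level this dimension is infinite.*

### Method

The starting point is the argument of Yousofzadeh [Y1, §3], which makes twisted localization available for affine superalgebras without any classification. There, injective root vectors translate the support, locally nilpotent pairs reflect it, and the roots $\pm\beta+\mathbb Z\delta$ produce a translation by a multiple of $\delta$. These moves push the supports of many subquotients onto one weight, contradicting a multiplicity bound.

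We apply the same moves to a *missing* weight. The structural input of [Y1] (Theorem ‡ and Remark 3.1(ii) there) assumes finite multiplicities, and Lemma 8 below replaces it. We combine this with a cone argument in the style of [DMP], applied to whole $\delta$-strings of root vectors. The proof of Theorem 3 also uses the Ore relation that underlies twisted localization [M].

## 2. Setting

By an affine Lie superalgebra we mean a contragredient superalgebra, with linearly independent simple roots, from van de Leur's list [vdL]. The list consists of $X^{(1)}$ for $X$ basic classical and the twisted types named below. For $A(n,n)^{(1)}$, this convention puts the outer grading derivation of $\mathfrak{psl}(n+1|n+1)$ in $\mathfrak h$.

In §§2–5, $\mathfrak g$ is one of the following:

- an affine Lie algebra or superalgebra;
- a subalgebra $\mathfrak l_P$ of an affine Lie algebra whose roots include $\delta$ and at least one real root.

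In the second case $\Delta$ and $Q$ denote the roots and root lattice of $\mathfrak l_P$.

A root $\alpha$ is *real* if $(\alpha,\alpha)\ne0$. We then put $\langle\nu,\alpha\rangle=2(\nu,\alpha)/(\alpha,\alpha)$ and $s_\alpha\nu=\nu-\langle\nu,\alpha\rangle\alpha$. Let $Q_{\rm re}$ be the lattice generated by the real roots. The *degree* of a root is its degree in the loop variable, so $\delta$ has positive degree.

The following facts are read off from the loop realizations; see [K, Ch. 7–8], [vdL] and [Y2, Tables 1–2].

**(F1)** The roots proportional to $\delta$ are the $n\delta$ with $n\in\mathbb Z\setminus\{0\}$; they are called *imaginary*. We have $(\delta,Q)=0$, and root spaces are finite-dimensional. There is $r\ge1$ such that $\Delta\cup\{0\}$ is a finite union of cosets of $r\mathbb Z\delta$, and translation by $r\delta$ preserves the parity of real roots. In particular $r\delta\in Q_{\rm re}$.

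**(F2)** For real $\alpha$ we have $\mathfrak g_\alpha=\mathbb Ce_\alpha$. If $\alpha$ is even, $e_{\pm\alpha}$ generate a copy of $\mathfrak{sl}_2$ and $\langle Q,\alpha\rangle\subset\mathbb Z$. If $\alpha$ is odd, $2\alpha$ is an even real root and $[e_\alpha,e_\alpha]\ne0$. Roots that are neither real nor imaginary are odd.

**(F3)** In the Lie algebra case, $[\mathfrak g_{m\delta},\mathfrak g_{n\delta}]=0$ for nonzero $m,n$ with $m+n\ne0$. The bracket $\mathfrak g_{n\delta}\times\mathfrak g_{-n\delta}\to\mathbb Cc$ is a nondegenerate pairing.

There are four possibilities for $Q/Q_{\rm re}$.

**Case 1: $Q=Q_{\rm re}$.** This covers all affine Lie algebras. It also covers $B(m,n)^{(1)}$, $G(3)^{(1)}$, $A(2k,2l-1)^{(2)}$, $A(2k,2l)^{(4)}$ and $D(k+1,l)^{(2)}$, where every non-real root is a sum of two real roots.

**Case 2: parity gives $Q/Q_{\rm re}\cong\mathbb Z/2$, and $\delta\in Q_{\rm re}$.** This covers $D(m,n)^{(1)}$ with $m\ge2$, $D(2,1;a)^{(1)}$, $F(4)^{(1)}$, and $A(2k-1,2l-1)^{(2)}$ with $(k,l)\ne(1,1)$. In these types all real roots are even and all odd roots are congruent modulo $Q_{\rm re}$.

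The underlying finite-dimensional superalgebra is simple, so its even part is spanned by brackets of odd elements. Hence each even root space of $\mathfrak g$ is spanned by brackets of odd root vectors. If the even root has degree $n$, both odd factors can be chosen of degree at least $n/2-4$.

**Case 3: $Q/Q_{\rm re}\cong\mathbb Z$, and $\delta\in Q_{\rm re}$.** This covers $A(m,n)^{(1)}$ and $C(n)^{(1)}$. The resulting grading is $\mathfrak g=\mathfrak g(-1)\oplus\mathfrak g(0)\oplus\mathfrak g(1)$, with $\mathfrak g(\pm1)$ odd.

**Case 4: $\mathfrak g$ is a Lie algebra, $Q=Q_{\rm re}+\mathbb Z\delta$, and $\delta\notin Q_{\rm re}$.** This covers the subalgebras $\mathfrak l_P$ not in Case 1. It is needed only for Theorems 2 and 3.

All these statements remain true when $\delta$ and the degree are replaced by their negatives.

Fix a simple weight module $V$ with support $S$, contained in the $Q$-coset $\Lambda$. Elements of $\Lambda\setminus S$ are called *holes*. A *line* is a subset $\nu+q\mathbb Z\delta$ of $\Lambda$, where $q$ is a positive multiple of $r$. A line is *empty* if it consists of holes.

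## 3. Nilpotence and root strings

Let $U_k\subset U(\mathfrak g)$ be the span of products of at most $k$ elements of $\mathfrak g$. For a subspace $A\subset\mathfrak g$, let $A^n$ be the span of products of $n$ elements of $A$. Call $A$ *nil* if each vector of $V$ is killed by some $A^n$. The next lemma is the familiar dichotomy of [Fe, DMP], stated for subspaces that may be infinite-dimensional.

**Lemma 5.** *Let $A$ be spanned by homogeneous root vectors, and suppose $(\operatorname{ad}A)^p\mathfrak g=0$. If $A^nv=0$, then $A^{n+pk}U_kv=0$ for all $k$. In particular, if $A$ kills a nonzero vector of $V$, then $A$ is nil.*

*Proof.* Let $x\in\mathfrak g$ and $m\ge p$. Moving $x$ to the left gives $A^mx\subset\sum_{i<p}\mathfrak gA^{m-i}$. Thus $A^nv=0$ implies $A^{n+p}\mathfrak gv=0$, and we iterate. The last assertion follows because $V=U(\mathfrak g)v$ for any nonzero homogeneous $v$. ∎

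Put $E=(Q\otimes\mathbb Q)/\mathbb Q\delta$. The image of $\Delta$ in $E$ is finite, and non-imaginary roots have nonzero image. So Lemma 5 applies to any sum of root spaces whose roots lie in $\gamma+\mathbb Z\delta$, for a fixed non-imaginary root $\gamma$.

In particular, for real $\alpha$ the operator $e_\alpha$ is either locally nilpotent or injective on $V$. We call $\alpha$ *nil* or *injective* accordingly. If $\alpha$ is injective, then $S+\alpha\subset S$.

**Lemma 6.** *Let $\alpha$ be a real root.*

(a) *Suppose $\pm\alpha$ are nil and $\nu\in S$. Then $\langle\nu,\alpha\rangle\in\mathbb Z$. If this integer is positive, $e_{-\alpha}$ is injective on $V^\nu$. If it is negative, $e_\alpha$ is injective on $V^\nu$.*

(b) *If $\pm\alpha$ are nil and even, then $s_\alpha$ preserves weight multiplicities and permutes the injective roots.*

(c) *If $\mu$ is a hole, then at least one of $\mu+\alpha$ and $\mu-\alpha$ is a hole.*

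*Proof.* Suppose $\pm\alpha$ are nil and even. Then $V$ is a direct sum of finite-dimensional $\mathfrak{sl}_2$-modules, which gives (a). For an $\mathfrak{sl}_2$-triple $e,h,f$ attached to $\alpha$, the operator $\exp(e)\exp(-f)\exp(e)$ acts compatibly on $V$ and on $\mathfrak g$, and moves weights by $s_\alpha$. This gives (b). For odd $\alpha$, part (a) follows from the even root $2\alpha$, since $e_{\pm\alpha}^2$ is a nonzero multiple of $e_{\pm2\alpha}$.

For (c), suppose $\mu\pm\alpha\in S$. Then $e_\alpha$ kills $V^{\mu-\alpha}$ and $e_{-\alpha}$ kills $V^{\mu+\alpha}$, so $\pm\alpha$ are nil. By (a), $\langle\mu,\alpha\rangle-2\ge0$ and $\langle\mu,\alpha\rangle+2\le0$. This is impossible. ∎

## 4. When there is an empty line

**Proposition 7.** *Suppose $\ell$ is an empty line and $\ell+\alpha$ meets $S$ for some real root $\alpha$. Then $V$ has a primitive vector.*

*Proof.* Let $\ell$ be a coset of $q\mathbb Z\delta$, and put $\bar S=S+q\mathbb Z\delta$. The non-imaginary roots form finitely many cosets $X$ of $q\mathbb Z\delta$. Put $A_X=\bigoplus_{\gamma\in X}\mathfrak g_\gamma$. If $A_X$ is not nil, it kills no nonzero vector, by Lemma 5. In that case
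$$\bar S+X\subset\bar S.\tag{1}$$
Let $K\subset E$ be the convex cone generated by the images of the cosets $X$ with $A_X$ not nil.

*We claim that $K\ne E$.* Otherwise the images of $\pm\alpha$ lie in $K$. Clearing denominators gives $k\ge1$ such that each of $\pm k\alpha$ is congruent modulo $q\mathbb Z\delta$ to a sum of roots from these cosets. By (1), $\bar S+k\alpha=\bar S$.

So for every $j\in\mathbb Z$ the line $\ell+jk\alpha$ is empty, while $\ell+(jk+1)\alpha$ contains some $\nu_j\in S$. Both $\nu_j-\alpha$ and $\nu_j+(k-1)\alpha$ are holes. Hence $k\ge2$, the roots $\pm\alpha$ are nil, and $e_{-\alpha}$ kills $V^{\nu_j}$. Lemma 6(a) gives
$$0\ge\langle\nu_j,\alpha\rangle=\langle\nu_0,\alpha\rangle+2jk\qquad\text{for all }j.$$
This is absurd, and the claim follows.

The cone $K$ is finitely generated. By Farkas' lemma there is a nonzero $\varphi:Q\to\mathbb Z$ with $\varphi(\delta)=0$ and $\varphi\le0$ on $K$. Then $\mathfrak g^+_\varphi=A_1\oplus\dots\oplus A_s$, where each $A_i$ is a nil subspace of the form $A_X$.

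Let $v$ be a nonzero weight vector. By the PBW theorem,
$$U(\mathfrak g_\varphi^+)v=\sum A_1^{n_1}\cdots A_s^{n_s}v .$$
Only finitely many tuples $(n_1,\dots,n_s)$ contribute. Indeed, $n_s$ is bounded because $A_s$ is nil. Once $n_{i+1},\dots,n_s$ are bounded, the vectors they produce lie in a fixed $U_bv$, and Lemma 5 bounds $n_i$.

Since $\varphi$ is constant on the roots of each $A_i$, the $\varphi$-grading of $U(\mathfrak g^+_\varphi)v$ has a top degree. Any nonzero weight vector of that degree is primitive. ∎

The same proof works for a finite-dimensional reductive Lie algebra, on setting $\delta=0$ so that lines are points. It then recovers the result of [DMP] that a non-dense simple weight module has a primitive vector.

## 5. When there is no empty line

In Lemmas 8–11 we assume:

> **(H)** $\Lambda_0\subset\Lambda$ is a coset of $Q_{\rm re}$ that meets $S$, contains a hole, and contains no empty line.

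**Lemma 8.** *There is a nonzero $q\in r\mathbb Z$ with $S-q\delta\subset S$.*

*Proof.* Fix a hole $\mu\in\Lambda_0$ and an even real root $\beta$. Put $\beta_n=\beta+nr\delta$ and
$$I=\{n\in\mathbb Z:\beta_n\text{ is injective}\},\qquad J=\{n\in\mathbb Z:-\beta_n\text{ is injective}\}.$$
If $m\in I$ and $n\in J$ are distinct, then $S+(m-n)r\delta\subset S$ and we are done. Assume there is no such pair.

If $I\cup J=\mathbb Z$, this assumption forces $I=\mathbb Z$ or $J=\mathbb Z$. Then all the $\mu-\beta_n$, or all the $\mu+\beta_n$, are holes, contradicting (H). So there is an integer $a\notin I\cup J$.

We have $s_{\beta_a}\beta_n=-\beta_{2a-n}$. By Lemma 6(b), $n\in I$ if and only if $2a-n\in J$. Such an $n$ differs from $a$, hence from $2a-n$. Our assumption therefore gives $I=J=\emptyset$, so all the roots $\pm\beta_n$ are nil.

For $\nu\in\Lambda$ we have
$$\langle\nu,\beta_n\rangle=\langle\nu,\beta\rangle+n\kappa,\qquad\kappa=2r(\nu,\delta)/(\beta,\beta).$$
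These numbers are integers, by Lemma 6(a) and (F2), and $\kappa$ does not depend on $\nu$.

Suppose $\kappa=0$. By Lemma 6(c), among $\mu$ and $\mu\pm\beta$ there is a hole $\mu'$ with $m=\langle\mu',\beta\rangle\ne0$. The elements $s_{\beta_n}\mu'=\mu'-m\beta-mnr\delta$, for $n\in\mathbb Z$, then form an empty line in $\Lambda_0$. This contradicts (H).

So $\kappa\neq0$. The conclusion is symmetric in $\pm\delta$, so we may assume $\kappa>0$. Given $\nu\in S$, choose $n$ with $\langle\nu,\beta_{n-1}\rangle\le0<\langle\nu,\beta_n\rangle$. By Lemma 6(a), $\nu-\beta_n\in S$. Since $\langle\nu-\beta_n,\beta_{n-1}\rangle\le-2$, the same lemma gives
$$\nu-r\delta=\nu-\beta_n+\beta_{n-1}\in S.\qquad∎$$

Replacing $\delta$ by $-\delta$ if necessary, we assume from now on that $q>0$.

**Lemma 9.** *For every $\nu\in\Lambda$, we have $\nu+n\delta\notin S\cap\Lambda_0$ for all $n\gg0$.*

*Proof.* Let $T$ be the union of the cosets of $q\mathbb Z\delta$ in $\Lambda_0$ that contain a hole. It is nonempty.

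Let $\mu\in\Lambda_0$ be a hole and $\alpha$ a real root. Suppose $\mu+\alpha+q\mathbb Z\delta\subset S$. Applying Lemma 6(c) to each of the real roots $\alpha+nq\delta$ shows that the line $\mu-\alpha+q\mathbb Z\delta$ is empty, contradicting (H). Thus $T+\alpha\subset T$ for every real root $\alpha$, and so $T=\Lambda_0$.

By Lemma 8, adding $q\delta$ to a hole gives a hole. Hence $S$ is bounded above in each coset of $q\mathbb Z\delta$ in $\Lambda_0$. Finally, $(\nu+\mathbb Z\delta)\cap\Lambda_0$ is a finite union of such cosets. ∎

Call a weight vector *smooth* if it is killed by all root spaces of sufficiently large degree. The smooth vectors span a submodule, because $xyv=[x,y]v\pm yxv$. So if one nonzero weight vector is smooth, all weight vectors are.

**Lemma 10.** *Either $V$ has a primitive vector, or there is a nonzero smooth vector $v\in V^\lambda$ such that $\lambda+n\delta\notin S$ for all $n\gg0$.*

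*Proof.* Lemma 9 and (F1) give the following.

> (∗) If $w\in V^\nu$, then $\mathfrak g_\gamma w=0$ for all roots $\gamma$ of sufficiently large degree with $\nu+\gamma\in\Lambda_0$.

If $S\subset\Lambda_0$, any nonzero weight vector therefore satisfies the second alternative. This settles Case 1. Assume from now on that $S\not\subset\Lambda_0$. In Cases 2 and 3 we have $\delta\in Q_{\rm re}$, so any $\lambda\in S\cap\Lambda_0$ has the required property, and it suffices to find one nonzero smooth vector.

*Case 2.* Take a nonzero weight vector $w$ with weight outside $\Lambda_0$. By (∗), it is killed by all odd root vectors of large degree. Their brackets span the even root spaces of large degree, so $w$ is smooth.

*Case 3.* Grade $V=\bigoplus_{j\in\mathbb Z}V_j$ by the cosets of $Q_{\rm re}$, with $V_0$ corresponding to $\Lambda_0$. If $V_1=0$ or $V_{-1}=0$, then the nonzero weight vectors of $V_0$ are primitive. Otherwise simplicity gives
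$$V=U(\mathfrak g(1))\,U(\mathfrak g(0))\,U(\mathfrak g(-1))\,V_{-1},$$
and hence $V_0=\mathfrak g(1)V_{-1}$.

Let $w\in V_{-1}$ be a weight vector and $y\in\mathfrak g(1)$. For root vectors $x\in\mathfrak g(1)$ of large degree, (∗) gives $xyw=-yxw=0$. So each vector of $V_0$ is killed by the root spaces of large degree in $\mathfrak g(1)$. The same holds for $\mathfrak g(-1)$ by symmetry, and for $\mathfrak g(0)$ by (∗).

*Case 4.* Let $a\in\mathfrak g_{n\delta}$ with $n\delta\notin Q_{\rm re}$. For real $\alpha$, the element $\alpha+n\delta$ is not a root, so $[a,e_\alpha]=0$. By (F3), $(\operatorname{ad}a)^2=0$. At level zero, $a$ commutes on $V$ with all root vectors, so its kernel and image are submodules. Thus:
$$\text{at level zero, such an }a\text{ acts as zero or bijectively.}\tag{2}$$
A bijective $a$ would give $S+n\delta=S$, contradicting Lemma 9. If all such $a$ act as zero, then $S\subset\Lambda_0$. So the level is nonzero.

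Choose $a\in\mathfrak g_\delta$ and $b\in\mathfrak g_{-\delta}$ with $[a,b]=1$ on $V$. By Lemma 9, $a$ is not injective, so it is locally nilpotent by Lemma 5. If $bw=0$, then $ba^nw=-na^{n-1}w$ for all $n\geq1$, and local nilpotence forces $w=0$. Hence $b$ is injective and $S-\delta\subset S$.

Since $\Lambda=\Lambda_0+\mathbb Z\delta$, Lemma 9 shows that every coset of $\mathbb Z\delta$ in $\Lambda$ contains a hole. All elements above that hole in the coset are also holes. So any nonzero weight vector satisfies the second alternative. ∎

**Lemma 11.** *$V$ has a primitive vector.*

*Proof.* We may take $v\in V^\lambda$ as in Lemma 10. Let $K\subset Q\otimes\mathbb Q$ be the convex cone generated by $-\delta$ and the injective real roots.

Since $v$ is smooth, the degrees of injective roots are bounded above. So $K$ is finitely generated: it suffices to take $-\delta$ and the highest injective root in each coset of $r\mathbb Z\delta$ that contains one.

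Moreover $\delta\notin K$. Otherwise some $k\delta$ with $k>0$ would be a sum of injective roots, and then $\lambda+jk\delta\in S$ for all $j\ge0$.

By Farkas' lemma there is $\varphi:Q\to\mathbb Z$ with $\varphi\le0$ on $K$ and $\varphi(\delta)>0$. All real roots of $\mathfrak g^+_\varphi$ are nil. Since $\varphi(\delta)>0$, only finitely many roots of $\mathfrak g^+_\varphi$ have degree below a given bound.

Choose a homogeneous basis of root vectors for $\mathfrak g^+_\varphi$. All but finitely many of them kill $v$. Among the exceptions, let $x_1,\dots,x_s$ be the non-imaginary ones and $y_1,\dots,y_t$ the imaginary ones. Order the basis so that the elements killing $v$ come last. By the PBW theorem, $U(\mathfrak g_\varphi^+)v$ is spanned by the vectors
$$x_1^{a_1}\cdots x_s^{a_s}\,y_1^{b_1}\cdots y_t^{b_t}\,v,$$
where odd elements have exponent at most one.

The weights of the $y_i$ are positive multiples of $\delta$, so only finitely many vectors $y_1^{b_1}\cdots y_t^{b_t}v$ are nonzero. Each even $x_i$ is a real root vector, so it is locally nilpotent. Hence $U(\mathfrak g^+_\varphi)v$ is finite-dimensional. A nonzero weight vector in it of top $\varphi$-degree is primitive. ∎

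We now drop assumption (H).

**Proposition 12.** *If $S+Q_{\rm re}\neq S$, then $V$ has a primitive vector.*

*Proof.* Some coset $\Lambda_0$ of $Q_{\rm re}$ contains both a weight and a hole. If it contains no empty line, apply Lemma 11. Otherwise, translate an empty line in $\Lambda_0$ by one real root at a time, along a path ending at a line that meets $S$. Proposition 7 applies at the first step that meets $S$. ∎

## 6. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* The implications 2⇒3 and 3⇒1 follow from the properties of $L_P(N)$ recalled in §1.

Suppose $S\ne\Lambda$. By Proposition 12 we may assume $S+Q_{\rm re}=S$. In Case 1 this is impossible, which already proves the theorem for affine Lie algebras.

In Case 2, $S$ is a single coset of $Q_{\rm re}$. Then all odd root vectors act as zero, hence all root vectors do. So $S$ is a single point, a contradiction.

In Case 3, grade $V=\bigoplus_j V_j$ by the cosets of $Q_{\rm re}$. Some $V_j$ is zero. So there is $j$ with $V_j\ne0$ and either $V_{j+1}=0$ or $V_{j-1}=0$. The nonzero weight vectors of this $V_j$ are primitive. ∎

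*Proof of Theorem 2.* Start with $P=\Delta$ and $N=V$. Suppose $V\cong L_P(N)$ and the support of $N$ is not stable under the real roots of $\mathfrak l=\mathfrak l_P$. Then $N$ has a primitive vector $w$ for $\mathfrak l$. If $\delta$ is a root of $\mathfrak l$, this is Proposition 12. Otherwise $\mathfrak l$ is finite-dimensional reductive, and the remark after Proposition 7 applies.

Extend the corresponding functional $\varphi$ to a homomorphism $Q\to\mathbb Q$, and append it to the list defining $P$. The new parabolic subset $P'$ satisfies $\mathfrak n_{P'}=\mathfrak n_P\oplus\mathfrak l^+_\varphi$ and $\mathfrak l_{P'}=\mathfrak l^0_\varphi$. Hence $V\cong L_{P'}(N')$ with $N'=U(\mathfrak l^0_\varphi)w$. The rank of the root lattice of $\mathfrak l$ drops at each step, so the process stops. ∎

## 7. Proof of Theorem 3

The "if" part holds because $L_P(N)^\lambda=N^\lambda$ for weights $\lambda$ of $N$. Conversely, suppose $V$ has a nonzero finite-dimensional weight space, and run the process in the proof of Theorem 2.

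**Step 1. If $N$ has a nonzero finite-dimensional weight space, so does $N'$.**

The module $N'$ is the top component of $N$ for the $\varphi$-grading. Choose $\nu$ of maximal $\varphi$-degree subject to $0<\dim N^\nu<\infty$.

Suppose first that all roots of $\mathfrak l^+_\varphi$ are real. Let $\alpha$ be one of them. It is nil, since the grading is bounded above. If $N^{\nu+\alpha}\ne0$, this space is infinite-dimensional, so $e_{-\alpha}$ has a kernel on it. Then $-\alpha$ is nil, and Lemma 6(a) gives $\langle\nu,\alpha\rangle\le-2$. So $s_\alpha\nu$ has the same multiplicity as $\nu$ and larger $\varphi$-degree, a contradiction. Thus $\mathfrak l^+_\varphi$ kills $N^\nu$, and by simplicity $N^\nu$ lies in the top component $N'$.

Otherwise $\delta$ is a root of $\mathfrak l$ and $\varphi(\delta)\neq0$. Then $\mathfrak l^0_\varphi$ is finite-dimensional, and so is each $\varphi$-graded component $U(\mathfrak l^+_\varphi)[k]$. Each weight component of $U(\mathfrak l^0_\varphi)$ is finitely generated as a right module over the zero weight component; this follows from Dickson's lemma applied to monomials in the associated graded algebra. Hence $W=U(\mathfrak l^0_\varphi)N^\nu$ has finite multiplicities.

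Since $N=U(\mathfrak l^-_\varphi)U(\mathfrak l^+_\varphi)W$, the top component is $N'=U(\mathfrak l^+_\varphi)[k]\,W$ for some $k$. It too has finite multiplicities.

Now let $N$ and $\mathfrak l$ be the final terms of the process, and let $Q_{\rm re}$ refer to $\mathfrak l$. The support of $N$ is $Q_{\rm re}$-stable, and $0<\dim N^\mu<\infty$ for some $\mu$.

**Step 2. Every nonzero real root vector of $\mathfrak l$ acts bijectively on $N$.**

Let $\alpha$ be a real root of $\mathfrak l$. All terms of the $\mathfrak{sl}_2$-module $\bigoplus_nN^{\mu+n\alpha}$ are nonzero. If $\pm\alpha$ were both nil, this would be a direct sum of finite-dimensional simple modules of unbounded dimensions. Infinitely many of them would meet $N^\mu$, which is impossible. So, changing the sign of $\alpha$ if necessary, $e=e_\alpha$ is injective.

The positive integers $\dim N^{\mu-n\alpha}$, $n\ge0$, are non-increasing, hence eventually constant. Therefore $D=\bigcap_{k}e^kN$ is nonzero. If $(\operatorname{ad}e)^p=0$, we have the Ore relation $xe^{k+p}\in e^kU(\mathfrak l)$ for $x\in\mathfrak l$. So $D$ is a submodule. Thus $D=N$, and $e$ is bijective.

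Complete $e$ to an $\mathfrak{sl}_2$-triple $e,h,f$. The Casimir element $h^2-2h+4ef$ commutes with $e$, so it has the same finite spectrum on every $N^{\mu+n\alpha}$. On a vector of $h$-weight $m$ killed by $f$, it acts by $m^2-2m$. Hence $f$ has a kernel on only finitely many of the spaces $N^{\mu+n\alpha}$. For $n\ll0$, no power of $f$ kills a nonzero vector of $N^{\mu+n\alpha}$. So $f$ is injective, and the previous paragraph shows that it is bijective.

In particular, the multiplicities of $N$ are constant on cosets of $Q_{\rm re}$. This proves the theorem if $\mathfrak l$ is finite-dimensional. Assume now that $\delta$ is a root of $\mathfrak l$.

**Step 3. Level zero.**

The proof of (2) does not use (H) or the existence of real roots. So each root vector with weight outside $Q_{\rm re}$ acts as zero or bijectively. Thus translation by the weight of any root vector acting nontrivially preserves multiplicities. By simplicity, all nonzero multiplicities of $N$ are equal.

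**Step 4. Nonzero level.**

The Heisenberg argument needed here goes back to [F1, FT]; we include a proof. Choose bases $(a_i)_{i\ge1}$ of $\bigoplus_{n>0}\mathfrak g_{n\delta}$ and $(b_i)_{i\ge1}$ of $\bigoplus_{n>0}\mathfrak g_{-n\delta}$, of weights $n_i\delta$ and $-n_i\delta$. We arrange that $n_1=1$, that $[a_i,b_i]=1$ on $N$, and that $[a_i,b_j]=0$ for $i\ne j$.

The operators $t_i=b_ia_i$ commute, so they have a common eigenvector $w\in N^\mu$, say $t_iw=\tau_iw$. The operator $a_i$ lowers the eigenvalue of $t_i$ by one, and $b_i$ raises it by one. Also
$$b_i^ka_i^k=t_i(t_i-1)\cdots(t_i-k+1),\qquad a_i^kb_i^k=(t_i+1)\cdots(t_i+k).\tag{3}$$

Suppose there are $i\ne j$ with $\tau_i\notin\mathbb Z_{\ge0}$ and $\tau_j\notin\mathbb Z_{<0}$. By (3), the vectors $a_i^{kn_j}b_j^{kn_i}w\in N^\mu$ are nonzero for all $k\ge0$. They have distinct $t_i$-eigenvalues, contradicting $\dim N^\mu<\infty$.

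So either all $\tau_i\in\mathbb Z_{\ge0}$ or all $\tau_i\in\mathbb Z_{<0}$. The substitution $(a_i,b_i,\delta)\mapsto(b_i,-a_i,-\delta)$ replaces $\tau_i$ by $-\tau_i-1$. We may therefore assume that all $\tau_i\in\mathbb Z_{\ge0}$.

By (3), distinct monomials in the $b_i$ send $w$ to nonzero vectors with distinct joint eigenvalues. Hence $\dim N^{\mu-nr\delta}$ is unbounded as $n\to\infty$. If $\mathfrak l$ had a real root, then $r\delta\in Q_{\rm re}$, contradicting Step 2. So all roots of $\mathfrak l$ are imaginary.

For $i>1$ with $\tau_i>0$, the vectors $b_1^{n_i}a_iw\in N^\mu$ are nonzero and have distinct joint eigenvalues. So only finitely many $\tau_i$ are nonzero. The vector $w'=\prod_ia_i^{\tau_i}w$ is nonzero by (3), and $b_ia_iw'=t_iw'=0$ for all $i$.

Each $b_i$ satisfies $(\operatorname{ad}b_i)^2\mathfrak l=0$, and no power of $b_i$ kills $w$. So $b_i$ is injective, by the argument of Lemma 5. Hence $a_iw'=0$ for all $i$. Thus $w'$ is primitive for $\mathfrak l$, and one more step of the process gives $V\cong L_{P'}(\mathbb Cw')$ with $\mathfrak l_{P'}=\mathfrak h$. ∎

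*Proof of Corollary 4.* Let $V$ be simple and dense. If some weight space is finite-dimensional, apply Theorem 3. Density forces $P=\Delta$, so all multiplicities are equal and the level is zero. Otherwise all weight spaces have countably infinite dimension, since $V$ is cyclic. ∎
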